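\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}

\title{Non-archimedean Definable GAGA and Proper Images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

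\begin{abstract}
We establish non-archimedean counterparts, in every characteristic,
of the o-minimal algebraization theorems of Bakker, Brunebarbe and
Tsimerman. Definable coherent subsheaves of an algebraic coherent
sheaf are algebraic, and the image of a scheme under a proper
definable morphism of rigid spaces is an algebraic space. The
schemes need not be proper or reduced, and the results apply in
particular to the rigid subanalytic sets of Lipshitz.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be an algebraically closed field, complete for a non-trivial
non-archimedean absolute value, and let $X$ be a separated scheme of
finite type over $K$, with rigid analytification $X^\an$. If $X$ is
not proper, analytic objects on $X^\an$ are usually not algebraic.
We study those which are definable in a first order structure on $K$.

In this introduction the structure is either a $C$-minimal expansion
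of the valued field $K$, or, when $K=\C_p$, a tame structure in the
sense of Oswal \cite{Os}. The main example is the structure of rigid
subanalytic sets \cite{Li}, which is $C$-minimal by \cite{LR}.
Definability of subsheaves and morphisms is made precise in
Definition~\ref{def:main}. It holds whenever they are described by
definable analytic functions on finitely many charts
(Remark~\ref{rem:charts}).

Our first result is a definable GAGA theorem.

\begin{theorem}\label{intro:gaga}
Let $F$ and $G$ be coherent sheaves on $X$. Every definable coherent
subsheaf or quotient of $F^\an$ is algebraic, and so is every
definable homomorphism $F^\an\to G^\an$. In particular, every
definable closed analytic subspace of $X^\an$, reduced or not, is
algebraic.
\end{theorem}

Over $\C$, Peterzil and Starchenko \cite{PS} proved that closed
analytic subsets of an algebraic variety are algebraic if they are
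definable in an o-minimal structure. Bakker, Brunebarbe and Tsimerman
\cite{BBT} extended this to coherent sheaves and to proper images,
and deduced Griffiths' conjecture on images of period maps. In the
non-archimedean setting, Oswal \cite{Os} proved the analogue of the
theorem of Peterzil and Starchenko over $\C_p$. As far as we know,
the analogues of the two theorems of \cite{BBT} have remained open.
Theorem~\ref{intro:gaga} gives the first, and our main result gives
the second.

\begin{theorem}\label{intro:image}
Let $\varphi:X^\an\to S$ be a proper definable morphism to a
separated rigid space. Then there are a proper morphism $f:X\to Y$ to
a separated algebraic space of finite type over $K$ and a closed
immersion $\iota:Y^\an\to S$ such that $\varphi=\iota\circ f^\an$.
\end{theorem}

The converse also holds (Theorem~\ref{thm:image}), so definability
characterizes the proper morphisms with algebraic image. When $X$ is
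proper, the question belongs to the theory of rigid Moishezon spaces,
for which see \cite{CoM}.

We take the overall plan of both proofs from \cite{BBT}. Subsheaves
are reduced to subbundles, and images are built using Hilbert
schemes, square-zero thickenings and Artin's contraction theorem
\cite{Ar}. In \cite{BBT} these steps take place in a category of
definable coherent sheaves, whose foundations rest on definable
triangulation and a definable Oka theorem. We construct no such
category. We work with finite jets at points, and we control all
points simultaneously by a uniform form of Chevalley's lemma
(Lemma~\ref{lem:chev}). This requires no topology on the definable
sets. In fact we show that both theorems hold in \emph{any} structure
in which definable closed analytic subsets are algebraic.

\subsection*{Terminology and Notation}
Schemes and algebraic spaces are separated and of finite type over
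$K$, unless another base ring is indicated. Rigid spaces are
separated. A point is a $K$-point, $\m_x$ is the maximal ideal at
$x$, and a hat denotes completion at a point. We often write $f$ for
$f^\an$.

A proper morphism $f:T\to S$, algebraic or analytic, is called
\emph{dominant} if $\OO_S\to f_*\OO_T$ is injective. In general the
kernel of this map defines the \emph{image} of $f$.

A \emph{structure} is a first order expansion of the field $K$, and
definable means definable with parameters. An expansion of the valued
field $K$ is \emph{$C$-minimal} if, in every elementary extension,
each definable subset of the line is a finite Boolean combination of
balls and points.

\begin{definition}
A structure has the \emph{Chow property} if, for every scheme $X$,
every definable closed analytic subset of $X^\an$ is Zariski closed
in $X$.
\end{definition}

Tame structures on $\C_p$ have the Chow property
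\cite[Corollary 4.13]{Os}. So does the pure field $K$, since a
constructible set has the same closure in the Zariski and valuation
topologies. The $C$-minimal case is Lemma~\ref{lem:chow} below.

We use the following standard facts.
\begin{itemize}
\item[(R1)] For a proper morphism of rigid spaces, higher direct
images of coherent sheaves are coherent and satisfy the theorem on
formal functions. A proper morphism with finite fibers is finite. If
$T\to T'$ is a surjective $S$-morphism and $T$ is proper over $S$,
then so is $T'$. See \cite[9.6]{BGR} and \cite[Appendix A]{CoA}.
\item[(R2)] Algebraic spaces have analytifications. Analytification
preserves fiber products, points, completed local rings and
reducedness, and it preserves irreducibility of schemes. It is exact
and faithful on coherent sheaves. A morphism $f$ is proper if and
only if $f^\an$ is, and then $R^if_*$ commutes with analytification.
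For an affinoid algebra $D$, the closed subspaces of
$(\PP^\nu)^\an\times\Sp D$ come from closed subschemes of
$\PP^\nu_D$. See \cite{CT,CoI,CoA,Ko}.
\item[(R3)] Morphisms of rigid spaces descend along faithfully flat
quasi-compact morphisms \cite[4.2]{CoA}. \'Etale morphisms lift
uniquely over nilpotent thickenings \cite[2.3]{Hu}.
\end{itemize}

By formal functions and Krull's intersection theorem, a dominant
proper morphism $\psi:T\to S$ gives, for every point $s$, an injection
\begin{equation}\label{eq:inj}
\widehat\OO_{S,s}\hookrightarrow
\prod_{t\in\psi^{-1}(s)}\widehat\OO_{T,t}.
\end{equation}

Finally we recall Artin's theorem. We need only two properties of the
formal modifications of \cite[(1.7)]{Ar}. The notion is \'etale local
on the target. Also, if $A$ is a Noetherian ring and $T\to\Spec A$ is
proper and an isomorphism outside $V(I)$, then its $I$-adic
completion is a formal modification \cite[(1.15)]{Ar}.

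\begin{theorem}[{\cite[Theorem 3.1]{Ar}, \cite[Tag 0GIB]{St}}]\label{artin}
Let $Y$ be a scheme, $E\subset Y$ a closed subset, and $\fY$ the
completion of $Y$ along $E$. Let $\fY\to\fS$ be a formal
modification of Noetherian formal algebraic spaces over $K$. Then
there are an algebraic space $Y'$, a closed subset $Z'\subset Y'$ and
a proper morphism $c:Y\to Y'$ with $c^{-1}(Z')=E$, such that $c$ is
an isomorphism outside $Z'$ and its completion along $Z'$ is
$\fY\to\fS$.
\end{theorem}

In our application $c$ is surjective, so $Y'$ is separated and
quasi-compact because $Y$ is.

\section{Jets and a Uniform Estimate}\label{sec:jets}
Fix a structure on $K$. For a coherent sheaf $F$ on a scheme $X$ and
$N\geq1$, put
\[
J^NF=\coprod_{x\in X(K)}F_x/\m_x^NF_x .
\]
We call its elements \emph{$N$-jets}. An algebraic, analytic or
formal germ $\sigma$ of $F$ at $x$ has an $N$-jet $j_x^N\sigma$.

Locally, embed $X$ in $\A^n$ and present $F$ as a quotient of
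$\OO_{\A^n}^a$. A jet is then represented by a point $x$ and $a$
Taylor polynomials of degree less than $N$, modulo the span of
finitely many vectors depending polynomially on $x$. Thus $J^NF$ is a
constructible set modulo a constructible equivalence relation, and it
makes sense to speak of its definable subsets. Truncation, the module
operations, and the maps induced by algebraic morphisms and
homomorphisms are constructible. The fibers of $J^NF$ have bounded
dimension. Hence the family of submodules generated by a definable
set of jets is definable.

\begin{definition}\label{def:main}
(i) A coherent subsheaf $\cE\subset F^\an$ is \emph{definable} if
\[
\{j^N_x\sigma\mid x\in X(K),\ \sigma\in\cE_x\}\subset J^NF
\]
is definable for every $N$. A quotient of $F^\an$, a homomorphism
$F^\an\to G^\an$, or a closed subspace of $X^\an$ is definable if its
kernel, its graph, or its ideal, respectively, is definable.

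(ii) For a morphism $\varphi:X^\an\to S$, let
$J^{r,N}(\varphi)\subset(J^N\OO_X)^r$ be the set of tuples
\[
(j^N_{x_1}\varphi^*g,\ldots,j^N_{x_r}\varphi^*g),\qquad
s\in S,\quad g\in\OO_{S,s},\quad x_1,\ldots,x_r\in\varphi^{-1}(s).
\]
We call $\varphi$ \emph{definable} if $J^{r,N}(\varphi)$ is definable
for all $r,N\geq1$.
\end{definition}

\begin{remark}\label{rem:charts}
Suppose that the valuation is definable. Let $g$ be an analytic
function with definable graph on an admissible open subset of
$(\A^n)^\an$. Its $N$-jet at $x$ is the unique polynomial $P$ of
degree less than $N$ with $g(x+h)-P(h)=O(|h|^N)$ as $h\to0$. This is
a first order condition, so the jets of $g$ are definable in any
characteristic. We draw two consequences, for $X$ affine and embedded
in $\A^n$.
\begin{itemize}
\item[(i)] A subsheaf $\cE\subset F^\an$ is definable if, on each of
finitely many definable open sets covering $X(K)$, it is generated by
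finitely many combinations of algebraic sections with such functions
as coefficients.
\item[(ii)] Suppose that finitely many open subspaces $S_i$ cover the
points of $S$, with immersions $c_i:S_i\to(\A^{n_i})^\an$. Suppose
that $\varphi^{-1}(S_i)$ is definable and that $c_i\circ\varphi$ is
given by such functions on finitely many definable open sets. Then
$\varphi$ is definable. Indeed, for $s\in S_i$, every germ at $s$ is
congruent modulo $\m_s^N$ to a polynomial of degree less than $N$ in
$c_i$.
\end{itemize}
\end{remark}

\begin{remark}
Definability of the underlying sets is not enough. If $g$ is an
entire function with infinitely many zeros, the ideal $(y^2,yg(x))$
on $(\A^2)^\an$ is not algebraic, although its zero set is a line.
\end{remark}

The next lemma concerns algebraic data only. For the identity
morphism it is a case of the uniform Artin--Rees theorem \cite{DO}.
Uniform Chevalley estimates of a similar kind are studied in
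\cite{BM}. We pass from a pointwise bound to a uniform one by the
usual compactness argument, as used for cell decomposition in
\cite{Cl}.

\begin{lemma}\label{lem:chev}
Let $f:T\to U$ be a proper morphism of schemes, $G$ a coherent sheaf
on $T$, and $E\subset f_*G$ a coherent subsheaf. For every $N$ there
are $L\geq N$ and $r\geq1$ with the following property. Each fiber
$f^{-1}(u)$ contains a set $\Phi_u$ of at most $r$ points such that,
for $\sigma\in\widehat E_u$,
\[
j^L_t\sigma=0\ \text{ in }G_t/\m_t^LG_t\ \text{ for all }t\in\Phi_u
\quad\Longrightarrow\quad \sigma\in\m_u^N\widehat E_u .
\]
\end{lemma}

We call $\Phi_u$ a \emph{detecting set}. The lemma applies in
particular to analytic germs $\sigma\in E^\an_u$.

\begin{proof}
Let $V_L(u)\subset\widehat E_u$ be the submodule of elements whose
$L$-jets vanish at all points of $f^{-1}(u)$. By the theorem on
formal functions, $\widehat E_u$ embeds in
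$\varprojlim_k\Gamma(T,G/\m_u^kG)$. A section of a coherent sheaf
with all jets zero is zero, by Krull's theorem. Hence
$\bigcap_LV_L(u)=0$. Chevalley's lemma \cite{Ch} states that a
decreasing sequence of submodules with zero intersection, in a finite
module over a complete Noetherian local ring, tends to zero in the
adic topology. So $u$ belongs to
\[
U_L=\{u\in U(K)\mid V_L(u)\subset\m_u^N\widehat E_u\}
\]
for some $L\geq N$.

The map $\widehat E_u\to G_t/\m_t^LG_t$ factors through
$E_u/\m_u^LE_u$. Thus membership in $U_L$ is a first order condition
on $L$-jets in the pure field $K$, and $U_L$ is constructible. The
sets $U_L$ increase and cover $U(K)$. As an uncountable algebraically
closed field, $K$ is $\aleph_1$-saturated, so one $U_L$ is all of
$U(K)$.

For this $L$, let $r\geq1$ bound the dimensions of the spaces
$E_u/\m_u^LE_u$. In such a space, any intersection of subspaces is
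the intersection of at most $r$ of them. This gives $\Phi_u$.
\end{proof}

\section{Algebraization of Coherent Subsheaves}\label{sec:gaga}
Theorem~\ref{intro:gaga} follows from the next theorem, together with
Oswal's theorem and Lemma~\ref{lem:chow}.

\begin{theorem}[Definable GAGA]\label{thm:gaga}
Suppose that the structure has the Chow property. Let $F,G$ be
coherent sheaves on a scheme $X$. Every definable coherent subsheaf
$\cE\subset F^\an$ equals $E^\an$ for a unique coherent subsheaf
$E\subset F$. Every definable homomorphism $F^\an\to G^\an$ is
algebraic.
\end{theorem}

\begin{lemma}\label{lem:shrink}
Let $F'\subset F$ be a coherent subsheaf with $\cE\subset F'^\an$. If
$\cE$ is definable in $F^\an$, then it is definable in $F'^\an$.
\end{lemma}

\begin{proof}
Given $N$, take $L$ from Lemma~\ref{lem:chev} for the identity of $X$
and $F'\subset F$. An $N$-jet of $F'$ comes from $\cE$ if and only if
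it is the truncation of an $L$-jet of $F'$ whose image in $J^LF$
comes from $\cE$. Indeed, if $\sigma\in F'_x$ and $e\in\cE_x$ have
the same image in $J^LF$, then $\sigma-e\in\m_x^N\widehat F'_x$. The
other implication is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaga}]
Uniqueness follows from (R2). Consider the coherent subsheaves
$F'\subset F$ with $\cE\subset F'^\an$, and put $\cQ=F'^\an/\cE$. By
Lemma~\ref{lem:shrink} with $N=1$, the fibers $\cQ(x)$ form a
definable family of quotients of the fibers $F'(x)$. The support of
$\cQ$ is therefore definable. It is also closed analytic, hence
Zariski closed. Choose $F'$ for which this support $Z$ is minimal. We
must show that $Z$ is empty.

Suppose not. Let $Z_1$ be an irreducible component of $Z$, with its
reduced structure, and let $z\in Z_1$ lie on no other component. Let
$\mathfrak p$ be a prime of $\OO_{X^\an,z}$ minimal over the ideal of
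$Z_1$. A power of that ideal kills $\cQ_z$, so
$(\cQ_z)_{\mathfrak p}$ has finite length. Among the choices of $F'$
with support $Z$, take one for which this length is minimal.

Let $Z^\circ\subset Z_1$ be a dense open subset on which
$F'|_{Z_1}$ is free, and let $d\geq1$ be the minimum of $\dim\cQ(x)$
on $Z^\circ$. The locus in $Z^\circ$ where $\dim\cQ(x)>d$ is closed
analytic and definable. By the Chow property it is a proper Zariski
closed subset, and we remove it. Now the restriction of $\cQ$ to
$(Z^\circ)^\an$ is locally free of rank $d$, and it gives an analytic
morphism from $Z^\circ$ to a Grassmannian.

The graph of this morphism is definable, so it is the analytification
of a reduced closed subscheme. The projection of that subscheme to
$Z^\circ$ is bijective and induces isomorphisms of completed local
rings, so it is an isomorphism. Thus the morphism is algebraic. We
obtain an algebraic locally free quotient $Q^\circ$ of
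$F'|_{Z^\circ}$ whose analytification is the restriction of $\cQ$.

Let $i:Z^\circ\to X$ be the inclusion, and put
$F''=\ker(F'\to i_*Q^\circ)$. Then $F'/F''$ is a torsion-free
coherent sheaf of rank $d$ on $Z_1$. The image of $\cE$ in
$(F'/F'')^\an$ is supported on $Z_1\setminus Z^\circ$. Each stalk of
this image is therefore killed by a non-zero element of the algebraic
local ring of $Z_1$. By flatness, such an element is not a zero
divisor on the stalk of $(F'/F'')^\an$. Hence the image is zero, and
$\cE\subset F''^\an$.

The support of $F''^\an/\cE$ is contained in $Z$, so it equals $Z$ by
minimality. But $(F'/F'')^\an_z$ has non-zero localization at
$\mathfrak p$, again by flatness. Thus $F''$ gives a smaller length
than $F'$, a contradiction.

Finally, the graph of a definable homomorphism is $\Gamma^\an$ for
some $\Gamma\subset F\oplus G$. The projection $\Gamma\to F$ is an
isomorphism by (R2), so the homomorphism is algebraic.
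\end{proof}

Oswal's theorem is stated over $\C_p$. To cover the other fields, we
verify the Chow property in the $C$-minimal case. The argument
follows the classical principle that an analytic set of bounded
degree is algebraic.

\begin{lemma}\label{lem:chow}
Every $C$-minimal expansion of $K$ has the Chow property.
\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to show that a definable closed
analytic subset $Z\neq X^\an$ of an integral affine scheme is not
Zariski dense. We have $\dim Z<\dim X$ by (R2). Taking the image
under a Noether normalization, we may assume that $X=\A^n$.

For an affine subspace $H\subset K^n$, the set of isolated points of
$Z\cap H$ is countable. Its coordinate projections therefore contain
no ball. This last assertion, for all $H$, passes to elementary
extensions, where $C$-minimality shows that the projections are
finite. By compactness there is an $m$ such that every $Z\cap H$ has
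at most $m$ isolated points.

Fix $d<n$, and let $Z_d$ be the reduced union of the $d$-dimensional
irreducible components of $Z$. We show that $Z_d$ lies in a
hypersurface of degree at most $m$.

Let $B_\rho$ be the closed polydisc of radius $\rho\in|K^\times|$
about $0$, with $\rho\geq1$ and $Z_d\cap B_\rho=\Sp D$ non-empty.
Rescale it to the unit polydisc. The reductions of the points of
$\Sp D$ form a variety $V$ of dimension $d$ over the residue field.
After a general linear change of coordinates over that field, each
$x_j$ with $j>d$ satisfies on $V$ an equation
$q_j(x_1,\ldots,x_d,x_j)=0$, where $q_j$ is monic in $x_j$ and its
degree in $x_j$ is its total degree. For any lift of this coordinate
change, $D$ is finite over $K\langle x_1,\ldots,x_d\rangle$, by
\cite[6.3.5, Theorem 1]{BGR}.

The lifts are Zariski dense in $\mathrm{GL}_n(K)$, so we can choose
one for which the projection is generically \'etale on each component
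of $\Sp D$. Let $e$ be its degree. A general fiber consists of $e$
points lying on no component of $Z$ outside $Z_d$. These are isolated
points of a set $Z\cap H$, so $e\leq m$.

Let $g\in K\langle x_1,\ldots,x_d\rangle[x_{d+1}]$ be the
characteristic polynomial of $x_{d+1}$ over the fraction field of the
base. It vanishes on $\Sp D$. Over a general point of the base, its
roots are the values of $x_{d+1}$ on the fiber. Every residue class
contains such a point. Hence $g$ has Gauss norm $1$, and each zero of
its reduction $\tilde g$ is a zero of $q_{d+1}$. So $\tilde g$
divides a power of $q_{d+1}$. Comparing the forms of highest degree
shows that $\tilde g$ has total degree $e$.

In the original coordinates this says that $g=\sum c_\alpha x^\alpha$
with $|c_\alpha|\leq\rho^{-|\alpha|}$, and that equality holds for
some $|\alpha|\leq m$. Let $P$ be the part of $g$ of degree at most
$m$. Its largest coefficient has absolute value at least $\rho^{-m}$,
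whereas
\[
|P|\leq(\rho_0/\rho)^{m+1}\quad\text{on }Z_d\cap B_{\rho_0}
\qquad(\rho_0\leq\rho).
\]
Fix $\rho_0$ and let $\rho\to\infty$. All norms on a
finite-dimensional $K$-vector space are equivalent, so the supremum
on $Z_d\cap B_{\rho_0}$ is not a norm on the polynomials of degree at
most $m$. Its kernels are non-zero and decrease as $\rho_0$ grows.
They have a common non-zero element, which vanishes on $Z_d$.
\end{proof}

\section{Algebraization of Proper Images}\label{sec:image}
Throughout this section the structure has the Chow property.

\begin{definition}
Let $\varphi:X^\an\to S$ be proper. An \emph{algebraization} of
$\varphi$ is a dominant proper morphism $f:X\to Y$ to an algebraic
space, with an isomorphism from $Y^\an$ onto the image of $\varphi$
which identifies $f^\an$ with $\varphi$.
\end{definition}

An algebraization is unique up to unique isomorphism. Indeed, given
two of them, the image of $X$ in $Y_1\times Y_2$ analytifies to the
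graph of an isomorphism. It therefore projects isomorphically onto
both factors.

We prove the following more precise form of Theorem~\ref{intro:image}.

\begin{theorem}[Definable Images]\label{thm:image}
A proper morphism $\varphi:X^\an\to S$ has an algebraization if and
only if it is definable.
\end{theorem}

For the pure field $K$, the theorem says that $\varphi$ has an
algebraization exactly when all the sets $J^{r,N}(\varphi)$ are
constructible. We begin with three general lemmas.

\begin{lemma}\label{lem:descent}
Let $f:T'\to T$ be a morphism of schemes and $\psi:T^\an\to S$ a
morphism. If $\psi$ is definable, so is $\psi\circ f$. The converse
holds if $f$ is proper and dominant.
\end{lemma}

\begin{proof}
The first assertion follows by pulling back jets. For the converse,
fix $r$ and $N$. Take $L$ and $r'$ from Lemma~\ref{lem:chev} for
$\OO_T\subset f_*\OO_{T'}$. We claim that $N$-jets $\mu_1,\ldots,\mu_r$
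at points $t_1,\ldots,t_r$ form an element of $J^{r,N}(\psi)$ if and
only if they extend to $L$-jets $\mu_i'$ with the following property:
for all choices of points $t'_{ik}\in f^{-1}(t_i)$, $k=1,\ldots,r'$,
the pullbacks of the $\mu'_i$ to the $t'_{ik}$ form an element of
$J^{rr',L}(\psi\circ f)$.

Necessity is clear. For sufficiency, note that $f$ is surjective, and
choose the $t'_{ik}$ to include a detecting set over each $t_i$. We
get a germ $g$ on $S$ such that $\psi^*g$ and $\mu'_i$ have the same
$L$-jets at all the $t'_{ik}$. Lemma~\ref{lem:chev} gives
$j^N_{t_i}\psi^*g=\mu_i$. The claim expresses $J^{r,N}(\psi)$ by a
first order formula.
\end{proof}

\begin{lemma}\label{lem:relation}
If $\psi:T^\an\to S$ is definable, then $T^\an\times_ST^\an$ is the
analytification of a closed subscheme $R\subset T\times T$. This $R$
is an equivalence relation, and it is proper over $T$ if $\psi$ is
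proper.
\end{lemma}

\begin{proof}
The relation $\psi(t)=\psi(t')$ is definable from $J^{2,1}(\psi)$.
Where it fails, the ideal of $T^\an\times_ST^\an$ is the unit ideal.
Where it holds, the $N$-jets of this ideal are generated by the
elements $\mu\otimes1-1\otimes\mu'$ with
$(\mu,\mu')\in J^{2,N}(\psi)$. So the ideal is definable, and
Theorem~\ref{thm:gaga} applies. The other assertions can be checked
after analytification.
\end{proof}

\begin{lemma}\label{lem:recognize}
Let $\psi_1:T\to S_1$ and $\psi_2:T\to S_2$ be dominant proper
morphisms of rigid spaces with the same fibers as sets. Suppose that,
for each fiber, the two injections \eqref{eq:inj} have the same
image. Then there is an isomorphism $S_1\to S_2$ taking $\psi_1$ to
$\psi_2$.
\end{lemma}

\begin{proof}
Let $S_3$ be the image of the proper morphism $(\psi_1,\psi_2)$. The
projection $S_3\to S_1$ is bijective, and by (R1) it is proper and
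hence finite. Let $s_3=(s_1,s_2)$ be a point of $S_3$. By
\eqref{eq:inj}, the three completed local rings
$A_i=\widehat\OO_{S_i,s_i}$ lie in one product, in which
$A_1=A_2\subset A_3$. The maximal ideal of $A_3$ is generated by
those of $A_1$ and $A_2$. Nakayama's lemma gives $A_1=A_3$. Thus
$S_3\to S_1$ is an isomorphism, and by symmetry so is $S_3\to S_2$.
\end{proof}

The next lemma deals with nilpotent elements.

\begin{lemma}\label{lem:square}
Let $\varphi:X^\an\to S$ be proper and definable. Let $X_0\subset X$
be a closed subscheme whose ideal $\cJ$ has square zero. If the
restriction of $\varphi$ to $X_0^\an$ has an algebraization, then so
does $\varphi$.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is dominant. Let $f_0:X_0\to Y_0$ be the
given algebraization, and put $M=f_{0*}\cJ$. Then
$M^\an=\varphi_*\cJ^\an$, and the ideal of $Y_0^\an$ in $S$ is
\[
\cI=\OO_S\cap M^\an\subset\varphi_*\OO_{X^\an}.
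\]
It has square zero.

Let $U\to Y_0$ be \'etale, with $U$ affine. Let $X_U\to X$ and
$S_U\to S$ be the \'etale morphisms lifting
$X_{0,U}=X_0\times_{Y_0}U$ and $U^\an$. The base change
$\varphi_U:X_U^\an\to S_U$ of $\varphi$ is proper and dominant. It is
also definable, because its fibers are those of $X_{0,U}\to U$ and
\'etale morphisms induce isomorphisms on jets. Put
\[
B(U)=\Gamma(X_U,\OO)\cap\Gamma(S_U,\OO)\subset\Gamma(X_U^\an,\OO).
\]
Membership in $\Gamma(S_U,\OO)$ can be tested on stalks, so $B$ is an
\'etale sheaf of algebras on $Y_0$. The restriction of an element of
$B(U)$ to $X_{0,U}$ lies in $\OO(U)$, because this is true after
analytification. We will show that $B(U)\to\OO(U)$ is surjective and
that its kernel algebraizes $\cI$.

Let $c\in\OO(U)$. The obstruction to lifting $f_0^*c$ to a function
on $X_U$ is a section of $R^1f_{0*}\cJ$ over $U$. Its analytification
vanishes, since $c$ lifts locally to $S_U$. So $f_0^*c$ has a lift
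$a\in\Gamma(X_U,\OO)$. Locally on $U^\an$ we can write $a=g+m$, with
$g$ in $\OO_{S_U}$ and $m$ in $M^\an$. The classes of these $m$ form
a section $\theta$ of $M^\an/\cI$ over $U^\an$. Let
\[
\cE=\{(h,m)\mid m\equiv h\theta\bmod\cI\}\subset(\OO_U\oplus M|_U)^\an .
\]
We claim that this coherent subsheaf is definable. Its stalk at $u$
is generated by the pairs $(1,m)$ with $a-m\in\OO_{S_U,u}$. So it
suffices to prove that, for each $N$, the set
\[
\Theta_N=\{j^N_um\mid u\in U(K),\ m\in M^\an_u,\ a-m\in\OO_{S_U,u}\}
\]
is definable.

Apply Lemma~\ref{lem:chev} successively to $M=f_{0*}\cJ$, to
$\cJ\subset\OO_{X_U}$, and to $\OO_U\subset f_{0*}\OO_{X_{0,U}}$. We
obtain integers $L\geq L_1\geq N$ and $r$, and a non-empty set
$\Phi_u$ of at most $r$ points over each $u$, such that:
\begin{itemize}
\item[(a)] if $m\in M^\an_u$, viewed as a function on $X_U^\an$, has
zero $L_1$-jets on $\Phi_u$, then $m\in\m_u^NM^\an_u$;
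\item[(b)] if the pullback of $h\in\OO_{U^\an,u}$ to $X_{0,U}^\an$
has zero $L$-jets on $\Phi_u$, then $h\in\m_u^{L_1}$.
\end{itemize}
An $L$-jet of $M$ at $u$ determines an $L$-jet of $\OO_{X_U}$ at each
point over $u$. We show that an $N$-jet $\mu$ of $M$ at $u$ lies in
$\Theta_N$ if and only if it extends to an $L$-jet $\mu'$ such that
\begin{equation}\label{eq:theta}
\bigl(j^L_{x_i}(a-\mu')\bigr)_{i=1}^r\in J^{r,L}(\varphi_U)
\quad\text{for all points }x_1,\ldots,x_r\text{ over }u .
\end{equation}
This is a first order condition, and it is clearly necessary.

Suppose that it holds, and let $m'\in M_u$ represent $\mu'$. There is
a $g\in\OO_{S_U,u}$ such that $a-m'-g$ has zero $L$-jets on $\Phi_u$.
Write $a=g_0+m_0$ with $g_0\in\OO_{S_U,u}$ and $m_0\in M_u^\an$. Then
$g-g_0$ and $m_0-m'$ have the same $L$-jets on $\Phi_u$. Restricting
to $X_{0,U}^\an$ and using (b), we can write
\[
g-g_0=i+g_1,\qquad i\in\cI_u,\quad g_1\in\m_u^{L_1}\OO_{S_U,u}.
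\]
Hence $m_0-m'-i$ has zero $L_1$-jets on $\Phi_u$. By (a), the germ
$m=m_0-i$ has $N$-jet $\mu$. Since $a-m=g_0+i$ lies in $\OO_{S_U,u}$,
we have $\mu\in\Theta_N$. This proves the claim.

By Theorem~\ref{thm:gaga}, $\cE=E^\an$ for some
$E\subset\OO_U\oplus M|_U$. The projection $E\to\OO_U$ is surjective,
and its kernel $I\subset M|_U$ satisfies $I^\an=\cI|_{U^\an}$. As $U$
is affine, $E$ has a section $(1,m)$. Then $a-m$ belongs to $B(U)$
and lifts $c$.

By uniqueness, the sheaves $I$ for varying $U$ form a coherent sheaf
on $Y_0$. We have obtained a square-zero extension
\[
0\longrightarrow I\longrightarrow B\longrightarrow\OO_{Y_0}
\longrightarrow0 .
\]
It is the structure sheaf of a first order thickening $Y$ of $Y_0$
\cite[Tag 05ZT]{St}. The inclusions $B(U)\subset\Gamma(X_U,\OO)$
define a morphism $f:X\to Y$ extending $f_0$, which is proper and
dominant. The natural map $\widehat B_u\to\widehat\OO_{S_U,u}$ is an
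isomorphism, because it is one on the ideal $\widehat I_u$ and on the
quotient $\widehat\OO_{U,u}$. Lemma~\ref{lem:recognize} now
identifies $f^\an$ with $\varphi$.
\end{proof}

For a reduced source, we first replace $\varphi$ by a modification
of its image.

\begin{lemma}\label{lem:hilb}
Let $X$ be reduced and non-empty. Let $\varphi:X^\an\to S$ be proper,
dominant and definable, and put $d=\dim S$. There exist a
quasi-projective scheme $Y$, a proper dominant definable morphism
$\pi:Y^\an\to S$, and a closed subset $E\subset Y$ such that:
\begin{itemize}
\item[(i)] $Z=\pi(E)$ has dimension less than $d$, we have
$E=\pi^{-1}(Z)$, and $\pi$ is an isomorphism outside $Z$;
\item[(ii)] there are proper morphisms of schemes
$p:\tilde X\to X$ and $q:\tilde X\to Y$, with $q$ dominant, such
that $\varphi\circ p=\pi\circ q$.
\end{itemize}
\end{lemma}

\begin{proof}
By Chow's lemma, $X$ is covered by the images of finitely many proper
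morphisms from integral quasi-projective schemes. Let $T\to X$ be one
of them, and let $\psi:T^\an\to S$ be the induced proper definable
morphism. Let $R\subset T\times T$ be the equivalence relation of
Lemma~\ref{lem:relation}. Its first projection is proper, and is flat
over a dense open subset $T^\circ$.

Choose a projective closure $\overline T$ of $T$. The classes $R_t$
give a morphism
\[
h:T^\circ\longrightarrow\mathrm{Hilb}(\overline T),\qquad t\mapsto R_t .
\]
Let $\overline Y_T$ be the reduced closure of its image. Let
$Y_T\subset\overline Y_T$ be the open set of subschemes contained in
$T$, and let $W\subset Y_T\times T$ be the universal family. Then
$W\to Y_T$ is proper and faithfully flat. Shrinking $T^\circ$, we may
assume that $h$ is flat, with dense open image $Y_T^\circ$.

Since $R$ is an equivalence relation, $R_t\times R_t\subset R$ for
every scheme-valued point $t$. So the inclusion
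$W\times_{Y_T}W\subset Y_T\times R$ holds after base change by $h$,
hence over $Y_T^\circ$. It then holds everywhere, because
$W\times_{Y_T}W$ is flat over the integral scheme $Y_T$. By (R3), the
composite $W^\an\to T^\an\to S$ descends to a morphism
$\pi_T:Y_T^\an\to S$.

Let $\tilde T\subset\overline Y_T\times T$ be the reduced closure of
the graph of $h$. It is proper and surjective over $T$. The pullback
of $R$ to $\tilde T$ is closed in $\tilde T\times\overline T$, and
over $T^\circ$ it equals the pullback of the universal family. The
latter is flat over $\tilde T$, so it is contained in the former. It
follows that $\tilde T$ maps into $Y_T$. Since $t\in R_t$, we see
that $\tilde T$ is a closed subscheme of $W$. Hence $\tilde T\to Y_T$
is proper and dominant, and the two morphisms $\tilde T^\an\to S$
agree. By (R1) and Lemma~\ref{lem:descent}, $\pi_T$ is proper and
definable. Its image is $\psi(T)$.

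Let $R'\subset Y_T\times Y_T$ be the equivalence relation of $\pi_T$.
Its pullback by $h\times h$ is $R\cap(T^\circ\times T^\circ)$. If
$(t,t')$ is a scheme-valued point of this intersection, then
$R_t=R_{t'}$, so $h(t)=h(t')$. By faithful flatness, $R'$ restricts
to the diagonal on $Y_T^\circ\times Y_T^\circ$. In particular $\pi_T$
is injective on $Y_T^\circ$, and $\dim Y_T\leq d$.

Now keep a minimal collection of the schemes $T$ whose images cover
$S$. Let $Y$ and $\tilde X$ be the disjoint unions of the
corresponding $Y_T$ and $\tilde T$, and let $\pi$ be the union of the
$\pi_T$. Then (ii) holds. The space $S$ is reduced and $\pi$ is
surjective, so $\pi$ is dominant. It is definable by
Lemma~\ref{lem:descent}. Its equivalence relation $R_Y$ is algebraic
and proper over $Y$.

The points of $Y_T$ related to a point of another component form a
closed subset, which is not all of $Y_T$ by minimality. Remove this
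subset from each $Y_T^\circ$. We get a dense open set
$Y^\circ\subset Y$ on which $R_Y$ is the diagonal. Let $E$ be the
$R_Y$-saturation of $Y\setminus Y^\circ$. It is closed, and
$Z=\pi(E)=\pi(Y\setminus Y^\circ)$ has dimension less than $d$. Over
$S\setminus Z$ the morphism $\pi$ is a proper monomorphism, hence a
closed immersion. As it is also dominant, it is an isomorphism there.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $\pi:Y^\an\to S$ and $E$ be as in Lemma~\ref{lem:hilb}. Suppose
that $\pi$ has an algebraization on every closed subscheme of $Y$
supported on $E$. Then $\pi$ has an algebraization.
\end{lemma}

\begin{proof}
Let $\cK$ be the radical ideal of $E$, and put $E_n=V(\cK^n)$. Let
$E_n\to Z_n$ be the algebraization of $\pi$ on $E_n$. Write
$\cI_n\subset\OO_S$ for the ideal of $Z_n^\an$, and put $\cI=\cI_1$.
By uniqueness, $Z_n$ is the image of $E_n$ in $Z_{n+1}$. We obtain a
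morphism
\[
\fY=\varinjlim E_n\longrightarrow\fS=\varinjlim Z_n .
\]
We check that it satisfies the hypotheses of Theorem~\ref{artin}.

First, there is an $m$ with
\begin{equation}\label{eq:adic}
(\cK^m)^\an\subset\cI\,\OO_{Y^\an}.
\end{equation}
At each point this holds for some $m$, by the Nullstellensatz and the
equality $E=\pi^{-1}(Z)$. By Nakayama's lemma, it holds at a point
exactly when $\cK^m$ is contained there in the algebraic ideal of
$E_{m+1}\times_{Z_{m+1}}Z_1$ in $Y$. These conditions define an
increasing Zariski open cover of $Y$, so one $m$ works everywhere.

Let $U\to Z_1$ be \'etale, with $U$ affine. Lift it to \'etale
morphisms $\Spec A_n\to Z_n$, put $A=\varprojlim A_n$, and let
$\fY_U$ be the corresponding formal scheme, \'etale over $\fY$. Since
each $E_n\to Z_n$ is dominant, $A$ is a subring of
$\Gamma(\fY_U,\OO)$ with the induced topology.

Choose $a_1,\ldots,a_k\in A$ lifting generators of
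$\ker(A_{m+1}\to A_1)$. By \eqref{eq:adic} and Nakayama's lemma,
$\cK^m\subset(a)\OO_{\fY_U}\subset\cK$ on $\fY_U$. Lifting algebra
generators of $A_1$ as well, we get a continuous homomorphism
\[
P=K[x_1,\ldots,x_l][[t_1,\ldots,t_k]]\longrightarrow A,
\qquad t_i\mapsto a_i,
\]
for which $\fY_U\to\Spf P$ is adic and proper. By
\cite[3.4]{EGA}, $\Gamma(\fY_U,\OO)$ is a finite $P$-module and its
topology is $(t)$-adic. The same is true of the submodule $A$, by the
Artin--Rees lemma. So $A$ is a Noetherian ring with the $(a)$-adic
topology. Thus $\fS$ is a Noetherian formal algebraic space, and
$\fY\to\fS$ is adic and proper.

Fix an immersion $Y\to\PP^\nu$. It makes $\fY_U$ a closed formal
subscheme of $\PP^\nu\times\Spf A$. By Grothendieck's existence
theorem \cite[5.1]{EGA}, $\fY_U$ is the completion of a closed
subscheme $T\subset\PP^\nu_A$. We claim that $T\to\Spec A$ is an
isomorphism outside $V(a)$.

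Let $\n$ be a maximal ideal of $A$. It contains $(a)$, so it is a
point of $U$. Let $s\in Z$ be its image. At each point $y$ over $s$,
the ideal $\cI_n\widehat\OO_{S,s}$ maps into
$\m_y^n\widehat\OO_{Y,y}$. By \eqref{eq:inj} and Chevalley's lemma,
these ideals tend to zero. For fixed $N$ and large $n$, it follows
that
\[
A/\n^N=A_n/\n^NA_n=\OO_{S,s}/\m_s^N .
\]
In particular
\begin{equation}\label{eq:complete}
\widehat A_\n=\widehat\OO_{S,s},
\end{equation}
compatibly with the maps to the rings $\widehat\OO_{Y,y}$. By
\eqref{eq:adic}, the infinitesimal fiber $\pi^{-1}(V(\m_s^N))$ is
contained in $E_n^\an$ for large $n$. It is therefore the
analytification of $T\otimes_AA/\n^N$.

Take an affinoid neighborhood $\Sp D$ of $s$. Since $\pi$ is proper,
$\pi^{-1}(\Sp D)$ is closed in $(\PP^\nu)^\an\times\Sp D$. By (R2) it
comes from a closed subscheme $T'\subset\PP^\nu_D$. The morphism
$T'\to\Spec D$ is an isomorphism near every closed point outside
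$V(\cI)$, as one sees on infinitesimal fibers. Since $D$ is Jacobson,
it is an isomorphism outside $V(\cI)$.

The base changes of $T$ and $T'$ to the ring \eqref{eq:complete} are
closed subschemes of projective space which agree modulo every power
of the maximal ideal. They are therefore equal. The ideals $(a)$ and
$\cI$ have the same radical in this ring. So our claim holds over
$\widehat A_\n$. By faithful flatness it holds over $A_\n$ for every
$\n$, and hence over $A$.

It follows that $\fY\to\fS$ is a formal modification.
Theorem~\ref{artin} gives a proper morphism $c:Y\to Y'$ with the same
fibers as $\pi$. Away from $E$ both are isomorphisms. At the other
points of the targets, \eqref{eq:complete} identifies the completed
local rings, compatibly with the maps to those of $Y$. In particular
$c$ is dominant. Lemma~\ref{lem:recognize} identifies $c^\an$ with
$\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
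Suppose that $f:X\to Y$ is an algebraization, and let $U\to Y$ be an
\'etale cover by an affine scheme. The set $J^{r,N}(\varphi)$ is
obtained by pulling back jets of $\OO_U$ to $X\times_YU$ and
transporting them along the \'etale projection to $X$. It is
therefore constructible.

Conversely, let $\varphi$ be definable. We may assume that it is
dominant, and we argue by induction on $d=\dim S$. The empty case is
trivial. Applying Lemma~\ref{lem:square} along the powers of the
nilradical, we may assume that $X$ is reduced.

Take $\pi$, $E$ and $\tilde X$ from Lemma~\ref{lem:hilb}. On a closed
subscheme supported on $E$, the morphism $\pi$ is proper and
definable, and its image has dimension less than $d$. By induction
and Lemma~\ref{lem:contract}, $\pi$ has an algebraization
$c:Y\to Y'$. We identify $Y'^\an$ with $S$. It remains to show that
$\varphi:X^\an\to Y'^\an$ is algebraic.

Let $U\to Y'$ be an \'etale cover by an affine scheme, and let
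$\psi:(X\sqcup U)^\an\to S$ be the induced morphism. The morphism
\[
X\sqcup(\tilde X\times_{Y'}U)\longrightarrow X\sqcup U
\]
is proper and dominant. Its composite with $\psi$ is the composite of
an algebraic morphism to $X$ with $\varphi$. Hence $\psi$ is
definable, by Lemma~\ref{lem:descent}. By Lemma~\ref{lem:relation},
$X^\an\times_SU^\an$ is the analytification of a closed subscheme
$C\subset X\times U$.

The projection $C\to X$ is \'etale and surjective, and the two
morphisms $C\times_XC\to Y'$ obtained from $C\to U$ agree. Both
assertions hold because they hold after analytification. So $C\to Y'$
descends to a morphism $f:X\to Y'$ with $f^\an=\varphi$. By (R2), $f$
is proper and dominant.
\end{proof}

\end{document}
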